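\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\hu}{\hat u}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Gevrey expansions for arbitrary analytic systems]{Gevrey expansions of solutions of arbitrary analytic systems of partial differential equations}
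\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider formal solutions, along a hypersurface, of an analytic system of partial differential equations. The system may be nonlinear, overdetermined and singular along the hypersurface. We prove that near a generic point, and in every direction, each formal solution is the asymptotic expansion of a holomorphic solution in a sector, with the same Gevrey order. In the real case it is the Taylor series of a smooth solution.
\end{abstract}

\maketitle

\section{Introduction}

Formal solutions of singular differential equations usually diverge, and the first question about them is whether they describe true solutions. For ordinary differential equations this is settled by the asymptotic existence theorem, which goes back to M. Hukuhara and J. Malmquist and whose Gevrey form is due to J.-P. Ramis and Y. Sibuya \cite{RS}: a formal power series solution is the expansion of a holomorphic solution in small sectors.

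In several variables one takes formal series along a hypersurface $Y$. In \cite{CG} F.-J. Castro-Jim\'enez and M. Granger realise the Gevrey solutions of a hypergeometric system with one row, at generic points of $Y$, as expansions of exponential integrals. With M.-C. Fern\'andez-Fern\'andez they extend this to other matrices in \cite{CFG}. For meromorphic connections with a good formal structure, sectorial solutions are provided by the work of H. Majima, C. Sabbah and T. Mochizuki \cite{Maj,Sab,Moc}. All these systems are holonomic. Beyond the holonomic case the closest results we know are those of S. \=Ouchi. He treats the characteristic Cauchy problem for one linear equation in \cite{Ou83}, and Gevrey solutions of one nonlinear equation, under additional conditions, in \cite{Ou95}. Linear evolution systems are considered by M. Garay \cite{Gar}.

In this paper we remove all hypotheses on the system. Let us take any finite system of analytic partial differential equations and any formal solution along $Y$, Gevrey or not. We prove (Theorem \ref{main}) that on a dense open subset of $Y$ this solution is, in every direction, the asymptotic expansion of a holomorphic solution on the product of a sector and a fixed neighbourhood in $Y$. The Gevrey order is preserved. This applies in particular to every coherent $\mathcal D$-module. For real analytic systems we obtain a Borel lemma: the formal solution is the Taylor series of a $C^\infty$ solution in a full neighbourhood (Theorem \ref{real}). The restriction to generic points is necessary. Our sectors are narrow, and we make no claim of summability or of representation by rapid decay cycles.

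The method is to improve an approximate solution in finitely many steps. Exponentially accurate approximate solutions are a classical tool for ordinary equations, see \cite{CRSS}. The accuracy and the size of the domain define a weight on differential operators, and this weight follows a path in a Gr\"obner fan, in the spirit of \cite{ACG}. Between two walls we use a form of the Riquier--Janet method. The main difficulty lies at certain walls, and is already visible for
\[
\partial_z^2u=z^{-1}\partial_yu+f,\qquad z=1/t,\quad Y=(t=0).
\]
Let $f$ be of size $e^{-cz}$ for $|y|<\rho$. Integration in $y$ improves the error as long as $c\rho$ is small, and integration from $z=\infty$ works when $c\rho$ is large. Shrinking the disc does not lead from the first situation to the second. We cross such a wall by writing the unknown as an integral of exponentials $e^{\eta y}$, as in the Ehrenpreis--Palamodov theory. The frequencies $\eta$ are confined to a set on which the equation in $z$ has an exponential dichotomy.

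The paper is organised as follows. In Section 2 we state the theorem and carry out the algebraic preparation. Section 3 introduces approximate solutions. We improve them between two walls in Section 4 and across a wall in Section 5. The proof is completed in Section 6, and a short last section treats real systems.

\section{Formal solutions along a hypersurface}

\subsection{Statement}
Let $(t,y)$ be coordinates on $X=\CC\times\CC^m$, and let $U$ be open in $Y=(t=0)$. We consider vector valued series $\hu=\sum_j\hu_j(y)t^j$ with $\hu_j$ holomorphic on $U$. Such a series is \emph{Gevrey of order} $1+1/k$ if $\sum\hu_jt^j/j!^{1/k}$ converges near $U$. For $u$ holomorphic on the product of a sector and an open subset of $U$, we write $u\sim\hu$ if $|u-\sum_{j<N}\hu_jt^j|\le C_N|t|^N$ for all $N$. The expansion is Gevrey of order $1+1/k$ if one can take $C_N=C^{N+1}N!^{1/k}$.

Let $\hu$ be a formal solution of a finite system
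\begin{equation}\label{syst}
\Phi\bigl(t,y,(\partial_t^j\partial_y^\beta u)_{j+|\beta|\le d_0}\bigr)=0,
\end{equation}
where $\Phi$ is vector valued and holomorphic near the values taken by its arguments for $u=\hu$, $t=0$, $y\in U$.

\begin{theorem}\label{main}
There is a dense open subset $U'\subset U$ with the following property. For every $y_0\in U'$ and $\theta\in\RR$ there are a sector $S$ around the direction $\theta$, a neighbourhood $U_0$ of $y_0$, and a holomorphic solution $u$ of \eqref{syst} on $S\times U_0$ such that $u\sim\hu$. If $\hu$ is Gevrey of order $1+1/k$, then $u$ can be chosen so that this expansion is Gevrey of order $1+1/k$.
\end{theorem}

\begin{corollary}
Let $\mathcal M$ be a coherent $\mathcal D_X$-module. Every section of $\mathcal Hom_{\mathcal D_X}(\mathcal M,\cO_{\widehat{X|Y}})$ is, at generic points of $Y$ and in every direction, the expansion of a holomorphic solution of $\mathcal M$ in a sector, with the same Gevrey order. \qed
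\end{corollary}

\begin{remark}
One cannot take $U'=U$. The series $\sum j!\,(ty)^j$ solves $t\partial_tu=y\partial_yu$. A solution holomorphic on $S\times\{|y|<\eps\}$ is a convergent series in $ty$, so it cannot have this expansion.
\end{remark}

We may assume that $u$ is scalar and $m\geq1$. Indeed, for $u=(u^1,\dots,u^p)$ we add variables $y'_l$, put $\tilde u=\sum y'_lu^l$, replace $u^l$ by $\partial\tilde u/\partial y'_l$, and add the equations $\partial^2\tilde u/\partial y'_l\partial y'_{l'}=0$.

It suffices to show that every ball $U_0\subset U$ contains a smaller ball whose points have the required property. In this section we shrink $U_0$ finitely many times.

\subsection{The equations satisfied by $\hu$}
Put $\delta_0=-t\partial_t$ and $\delta_i=\partial/\partial y_i$. For $\alpha\in\ZZ^{m+1}$ write $\alpha=(\alpha_0,\alpha')$ and $|\alpha|=\sum\alpha_i$. The unit vectors are $e_0,\dots,e_m$. Let $u_\alpha$ be a variable standing for $\delta^\alpha u$, and set
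\[
w_\alpha=t^{-N_\alpha}\bigl(u_\alpha-(\delta^\alpha\hu)^{\le N_\alpha}\bigr),
\]
where the superscript denotes truncation in $t$. Let $\cB$ be the ring of functions $t^{-N}\Psi(t,y,w)$, where $\Psi$ involves finitely many $w_\alpha$ and is holomorphic near $\{0\}\times U_0\times\{0\}$. The integers $N,N_\alpha$ are arbitrary and can always be increased.

The ring $\cB$ is stable under the total derivatives $\delta_i$ and contains the components of $\Phi$. Each $F\in\cB$ has a value $F(\hu)$ in the field $\LL$ of Laurent series in $t$ with coefficients meromorphic on $U_0$. If $u\sim\hu$, then $F(u)$ is defined and $F(u)\sim F(\hu)$. If $F(\hu)\ne0$, then $F$ is invertible after shrinking $U_0$, as one sees by increasing the $N_\alpha$.

Let $I_N$ be the set of $F\in\cB$ of order at most $N$ with $F(\hu)=0$. Let $J_N\subset\LL[\delta]$ be the $\LL$-span of their linearisations $F'=\sum(\partial F/\partial u_\alpha)(\hu)\delta^\alpha$. Then $\delta_iJ_N\subset J_{N+1}$.

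The \emph{position} of a term $c\delta^\alpha$ is $(\operatorname{val}_tc,\alpha)$. By an \emph{order} we mean a total ordering $\prec$ of the group $\ZZ\times\ZZ^{m+1}$ with $(1,0)\prec0\prec(0,e_i)$. Let $\Lambda_N$ be the set of exponents of leading terms of elements of $J_N$. Then $J_N$ projects bijectively onto $\LL^{\Lambda_N}$. The vectors $(N-|\alpha|,\alpha)$, $\alpha\in\Lambda_N$, are the exponents of a monomial ideal in $m+2$ variables with Hilbert function $\dim J_N$. This ideal can only increase when $U_0$ shrinks. We may therefore assume that no further shrinking changes any $\dim J_N$.

\begin{lemma}\label{gen}
Fix an order. After shrinking $U_0$, the ideal $I_N$ is generated by functions $F_\alpha=u_\alpha-\varphi_\alpha$, $\alpha\in\Lambda_N$, where $\varphi_\alpha$ involves only those $u_\beta$ with $\beta\notin\Lambda_N$ for which $\delta^\beta$ occurs in $F'_\alpha$. Any elements of $I_N$ whose linearisations form a basis of $J_N$ also generate $I_N$, after shrinking $U_0$.
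\end{lemma}

\begin{proof}
Take elements of $I_N$ whose linearisations form a basis. After multiplying by the inverse of a Jacobian matrix we get $G_\alpha$, $\alpha\in\Lambda_N$, with $(\partial G_\alpha/\partial u_\beta)(\hu)$ the identity matrix on $\Lambda_N$. Let the other first derivatives be $O(t^{-K})$. Take $N_\alpha=M$ on $\Lambda_N$ and $N_\beta=M+K+1$ elsewhere. For large $M$, Taylor's formula gives $t^{-M}G_\alpha=w_\alpha+t\Psi_\alpha$ with $\Psi_\alpha$ holomorphic. The implicit function theorem gives the $F_\alpha$, which generate the same ideal as the $G_\alpha$. Moreover every $F\in I_N$ is congruent modulo this ideal to some $F_1\in I_N$ free of the $u_\alpha$, $\alpha\in\Lambda_N$.

The linearisation of $F_1$ lies in $J_N$ and has no component in $\Lambda_N$, so it vanishes. Thus each $\partial F_1/\partial u_\beta$ is again in $I_N$. By induction all derivatives of $F_1$ in the $u_\beta$ vanish at $\hu$, and hence $F_1=0$. The same argument shows that $\partial\varphi_\alpha/\partial u_\beta$ is zero if it vanishes at $\hu$.
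\end{proof}

\subsection{Standard bases}
Only finitely many monomial ideals have a given Hilbert function \cite{Mac}. So there is $d\ge\max(d_0,1)$ such that the above ideals are generated in degree at most $d$, for all orders and all linear coordinates $y$. Fix real numbers $a_1>\dots>a_m$, linearly independent over $\mathbb Q$, with $|a_i-1|<1/(4d)$.

We now choose the linear coordinates, by the argument used for generic initial ideals \cite[\S15.9]{Eis}. Replace $\delta$ by commuting variables $\xi$. Decompose the Pl\"ucker vector of $J_d$ according to total degree and degree in $\xi_0$, and let $\pi_1,\pi_2,\dots$ be the leading coefficients in $t$ of the nonzero components. Give $\xi_i$ the weight $a_i$ for $i\ge1$. We take coordinates in which the highest weight occurring in each $\pi_l$ is as large as possible. This is a generic condition. The part of highest weight of $\pi_l$ is then killed by the derivations
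\begin{equation}\label{der}
\xi_i\,\partial/\partial\xi_j,\qquad 1\le i<j\le m,
\end{equation}
since otherwise their exponentials would produce a higher weight.

For each order put $\Lambda=\Lambda_d$, and call $(F_\alpha)_{\alpha\in\Lambda}$ its \emph{system}. Suitable $\delta^\beta F_\alpha$ with $|\beta|\le d$ have distinct leading exponents filling $\Lambda_{2d}$. They generate $I_{2d}$ by Lemma \ref{gen}. For $\alpha,\tilde\alpha\in\Lambda$, with componentwise maximum $\bar\alpha$, we obtain exact identities in $\cB$:
\begin{equation}\label{ident}
\delta^{\bar\alpha-\alpha}F_\alpha-\delta^{\bar\alpha-\tilde\alpha}F_{\tilde\alpha}=\sum c_{\alpha^*\beta}\,\delta^\beta F_{\alpha^*},\qquad c_{\alpha^*\beta}(\hu)\,\delta^{\alpha^*+\beta}\prec\delta^{\bar\alpha}.
\end{equation}
The choices depend only on $(\Lambda_d,\Lambda_{2d})$, so finitely many systems and identities serve for all orders.

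We treat separately the order $\prec_\infty$ that compares $(|\alpha|,-\operatorname{val}_tc,a\cdot\alpha')$ lexicographically. By Lemma \ref{gen} its $F_\alpha$ have order $|\alpha|$. Using $I_{|\bar\alpha|}$ instead of $I_{2d}$, we arrange that only terms with $|\alpha^*+\beta|\le|\bar\alpha|$ occur in its identities.

We now fix any $y_0\in U_0$ and translate it to $0$.

\subsection{Walls}
The \emph{relative position} $(\fv,\mu)$ of a non-leading term of some $F'_\alpha$ is its position minus $(0,\alpha)$. For a term on the right of \eqref{ident}, it is the position of $c_{\alpha^*\beta}(\hu)\delta^{\alpha^*+\beta}$ minus $(0,\bar\alpha)$. Let $\mathcal P$ be the finite set of all these vectors. We use two families of weights, with values compared lexicographically:
\begin{align*}
\text{exponential:}&\quad (k|\mu|-\fv,\ b|\mu|+a\cdot\mu'), && k>0,\ b\in\RR,\\
\text{logarithmic:}&\quad (-\fv,\ k|\mu|-\mu_0,\ b|\mu|+a\cdot\mu'), && k\ge1,\ b\in\RR.
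\end{align*}
In each family the parameters $(k,b)$ are also ordered lexicographically. A \emph{wall} is a value of $(k,b)$ for which some element of $\mathcal P$, called a \emph{tie}, has weight zero. There are finitely many walls. By the independence of the $a_i$, ties satisfy $|\mu|\neq0$, and $\mu/|\mu|$ is the same for all ties at a given wall. We put $\chi=|\mu'|/|\mu|$.

In a \emph{gap} between two walls the weights of the elements of $\mathcal P$ have constant signs. We attach to the gap the system of the order defined by a generic parameter in it, with $k>1$ in the logarithmic family. For the last exponential gap we use $\prec_\infty$. All relative positions of this system have negative weight throughout the gap. Its ties have $|\mu|<0$ at the lower wall and $|\mu|>0$ at the upper wall.

Consider a wall and the system of the following gap. Define $P_\alpha\in\CC[\xi]$ by keeping the leading term and the ties in $F'_\alpha$, and replacing each coefficient by its leading coefficient in $t$ at $y=0$.

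\begin{lemma}\label{initial}
The ideal $J^0$ generated by the $P_\alpha$ is stable under the derivations \eqref{der}. The leading terms and ties of \eqref{ident} give relations between the $P_\alpha$ which generate all relations.
\end{lemma}

\begin{proof}
The exterior product of the initial forms of the $F'_\alpha$ is nonzero, so it is the initial form of the Pl\"ucker vector. It is therefore a combination of highest parts of the $\pi_l$, and the derivations preserve the span of the initial forms. Since $\xi^\alpha$ has coefficient $1$ in the form of index $\alpha$ and $0$ in the others, this persists at $y=0$.

Ties have $|\mu|<0$, so $\xi^\alpha$ is the leading monomial of $P_\alpha$ for any monomial order refining the degree. The initial forms of \eqref{ident} reduce all $S$-polynomials to zero. By Schreyer's theorem \cite[Th.~15.10]{Eis} these reductions generate the relations.
\end{proof}

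\section{Approximate solutions}

Fix $\theta$ and write $t=e^{i\theta-\tau}$, so that $\delta_0=\partial/\partial\tau$. We use coordinates $x=(x_0,y)$, where $x_0=\tau$ in the \emph{exponential scale} and $x_0=\log\tau$ in the \emph{logarithmic scale}. The derivatives in $x$ are denoted $\partial$. For real $s$ let
\[
P_s(r,\rho)=\{|x_0-s|<r,\ |y_i|<\rho_i\},
\]
with $r$ small. We also write $\rho_0=r$. All estimates are for $s\ge s_0$, and $s_0$ is increased freely. A function is \emph{flat} if it is $O(|t|^N)$ for every $N$. The letter $K$ denotes unspecified large constants.

An \emph{approximate solution of accuracy $E(s)$ and size $(r,\rho)$} is a holomorphic function $u\sim\hu$ on $\bigcup_sP_s(r,\rho)$ such that $|F_\alpha(u)|\le e^{-E(s)}$ on $P_s$. Here $e^{-E}$ is always flat. Since each system generates $I_d$, changing the system at worst replaces $E$ by $E/2$. A function annihilating one system solves \eqref{syst}.

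In the logarithmic scale we substitute $\delta_0=e^{-x_0}\partial_0$ and multiply $F_\alpha$ by $e^{\alpha_0x_0}$. In both scales we then have
\begin{equation}\label{eq}
F_\alpha(u+v)=f_\alpha+\partial^\alpha v+\sum c_{\alpha\beta}\partial^\beta v+\cN_\alpha[v],\qquad f_\alpha=F_\alpha(u).
\end{equation}
The remainder $\cN_\alpha$ is holomorphic in $x$ and in the derivatives of $v$ of order at most $d$, when these are bounded by $|t|^K$. It is bounded by $|t|^{-K}$ and vanishes to second order at $v=0$. The identities \eqref{ident} hold at $u+v$, in the same form with $\partial$ in place of $\delta$. Their coefficients change by flat functions when $v$ is flat.

For a term with coefficient $c$ and relative exponent $\mu$, in \eqref{eq} or \eqref{ident}, we set
\[
\langle c\rangle(E)=\sup_{P_s}|c|\;r^{-\max(\mu_0,0)}\rho^{-\mu'}E^{|\mu|}.
\]

The first lemma will show that it is enough to solve some of the equations.

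\begin{lemma}\label{prop}
There is $\kappa>0$, depending only on $m$ and $d$, with the following property. Let $R_1,R_2,\dots$ be finitely many holomorphic functions bounded by $1$ for $|x_i|<2$. Let $N\ge1$ and $D=\partial/N$. Suppose that for each $l$ and $|n|\le N$ the number $D^nR_l(0)$ differs by at most $2^{-N}$ from a number
\[
D^{n^*}\Bigl(\sum c_{\beta l'}D^\beta R_{l'}\Bigr)(0),\qquad |n^*|\le|n|,\quad|\beta|\le d,\quad\sum\sup_{|x_i|<2}|c_{\beta l'}|\le2^{-m-2},
\]
with holomorphic $c_{\beta l'}$. Then $|R_l|\le Ce^{-\kappa N}$ for $|x_i|<\kappa$, with $C=C(m,d)$.
\end{lemma}

\begin{proof}
Let $M_j=\max_{l,|n|\le j}|D^nR_l(0)|$. Cauchy's inequalities give $M_N\le1$. Together with the Leibniz rule they give $M_j\le2^{-N}+M_{j+d}/2$ for $j+d\le N$. Hence $M_{\lfloor N/2\rfloor}\le C2^{-N/2d}$. For $|x_i|<\kappa$, the Taylor terms of degree at most $N/2$ contribute at most $C2^{-N/2d}e^{(m+1)\kappa N}$, and the others at most $C\kappa^{N/2}$.
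\end{proof}

\begin{lemma}\label{glue}
Let $E=Ce^{ks}$ with $kr\le1/100$. Let $s_\ell$ increase to infinity, with $s_{\ell+1}-s_\ell\le r/10$ and $\ell=O(e^{Ks_\ell})$. Let $V_\ell$ be holomorphic on $P_{s_\ell}(r,\rho)$, with $|V_{\ell+1}-V_\ell|\le e^{-E(s_\ell)}$ on the common domain. Then there is a holomorphic function $v$ such that $|v-V_\ell|\le e^{-E(s_\ell)/4}$ on $P_{s_\ell}(r/10,\rho)$ for large $\ell$.
\end{lemma}

\begin{proof}
Glue a subsequence of the $V_\ell$, with spacing comparable to $r/10$, by a partition of unity in $\re x_0$. On the half strip $|\operatorname{Im}x_0|<r/5$ the result $\tilde v$ satisfies $\partial\tilde v/\partial\bar x_0=O(e^{-3E/4})$. Subtract $e^{-E(x_0)/2}$ times the Cauchy transform in $x_0$ of $e^{E(x_0)/2}\partial\tilde v/\partial\bar x_0$.
\end{proof}

\section{Approximate solutions between two walls}

Let $E_-=C_-e^{k_-s}$ or $E_-=C_-s^{d+2}$, and put $\vartheta=\min(1,E_-'/E_-)$. Let $E_+=C_+e^{k_+s}$ or $E_+=\infty$. Here $k_\pm>0$, and $k_+>1$ in the logarithmic scale. Let $G(s)$ satisfy $G\ge4E_-$ and $G'\ge4E_-'$, with $e^{-G}$ flat.

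\begin{proposition}\label{gap}
There is $\eps>0$, depending only on $m,d,k_\pm$, with the following property. Let $u$ have accuracy $2G$ and size $(r,\rho)$, with $r\le\eps$ and $E_-\le\eps E_+$. Assume that for large $s$:
\begin{enumerate}
\item[(a)] $\langle c\rangle(E)\le\eps$ for $E_-\le E\le E_+$, for all terms of \eqref{eq} and \eqref{ident};
\item[(b)] the terms of \eqref{eq} satisfy $\langle c\rangle(E_-)\le\eps\vartheta^d$ if $|\mu|<0$, and $\langle c\rangle\le\eps e^{-s/2}$ if $|\mu|=0$ and $\mu_0<0$;
\item[(c)] if $E_+=\infty$, no derivative with $|\mu|>0$ occurs in \eqref{ident} or in \eqref{eq}, including $\cN_\alpha$.
\end{enumerate}
Then there is $v=O(e^{-G/2}+e^{-\eps E_+})$ such that $u+v$ has accuracy $\eps E_+$ and size $(\eps r,\eps\rho)$. If $E_+=\infty$, then $u+v$ is an exact solution.
\end{proposition}

\begin{proof}
The constants $C$ in this proof depend only on $m,d,k_\pm$.

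\emph{The iteration.} We work with formal series $v$ in $y$ whose coefficients are functions of $s$, and write $v_n(s)=\partial^nv(s,0)$. For each $n'\in\NN^m$ which dominates some $\alpha'$, $\alpha\in\Lambda$, choose such an $\alpha=\alpha(n')$ with $\alpha_0$ minimal. Call $n$ \emph{principal} if $n\ge\alpha(n')$. Define $\cT v$ by
\begin{equation}\label{T}
(\cT v)_n=v_n-F_\alpha(u+v)_{n-\alpha}\qquad(n\text{ principal},\ \alpha=\alpha(n')).
\end{equation}
For $n_0<\alpha_0$ we get $(\cT v)_n$ by integration from $s=+\infty$. If $\alpha(n')$ does not exist we put $(\cT v)_n=0$.

\emph{The weights.} Put $\nu=1/(2d)$. For $|n|\le E_+$ put $\Omega=\max(|n|,E_-)$ and
\begin{gather*}
\Theta=\tfrac13\bigl(\vartheta(E_-/\Omega)^\nu+(\Omega/E_+)^\nu+e^{-\nu s}\bigr),\\
\psi_j=\min\bigl(1,(E_-/j)^\nu\bigr)-(j/E_+)^\nu-e^{-\nu s},\qquad
w_0(n)=\frac{e^{\psi_1+\dots+\psi_{|n|}}}{|n|!}\prod_{i=0}^m\Bigl(\frac{\rho_i}{C_0}\Bigr)^{n_i},\\
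w(n)=w_0(n)\,e^{G}(1+|n|)^d\,(r\Theta)^{\max(d-n_0,0)}\prod_{j=1}^{|n|}\min(1,j/E_-).
\end{gather*}
The $\psi_j$ are bounded, decrease with $j$ and increase with $s$. We have three properties.

(W1) Up to factors depending only on $d$, the ratio $w(n)/w(n+e_i)$ equals $C_0\Omega/\rho_i$, except for $i=0$ and $n_0<d$, when it equals $C_0\Theta\Omega$. Since $\Theta\Omega\to\infty$ uniformly, we can fix $C_0=C_0(d)$ so that $n_iw(n)\le\frac12\rho_iw(n-e_i)$ for all $i$.

(W2) $\partial_s\log w(n)\ge\Theta\Omega/C$. Indeed $e^G$ and the last product together contribute at least $3E_-'$, which suffices for $|n|\le2E_-$. For larger $|n|$ one uses the $\psi_j$ with $|n|/2\le j\le|n|$. The power of $\Theta$ contributes $O(1)$.

(W3) $\binom{n+\tilde n}{n}w_0(n+\tilde n)\le w_0(n)w_0(\tilde n)$, because the $\psi_j$ decrease with $j$.

Define
\[
\|v\|_j=\sum_n\sup\{w(n)|v_n(s)|:\ s\ge s_0,\ |n|+2dj\le E_+(s)\}.
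\]
We claim that, for $v,\tilde v$ in the unit ball of $\|\cdot\|_j$,
\begin{equation}\label{contr}
\|\cT0\|_1\le\tfrac14,\qquad\|\cT v-\cT\tilde v\|_{j+1}\le\tfrac12\|v-\tilde v\|_j .
\end{equation}
Note that $(\cT v)_n(s)$ involves only $v_p(s')$ with $|p|\le|n|+2d$ and $s'\ge s$. By (W1) and (W2), each integration from infinity costs a factor $C$. So it suffices to estimate the principal coefficients.

The term $f_\alpha$ contributes $O(e^{-G})$, by Cauchy's inequalities and (W1).

For a term $c\partial^\beta v$, the Leibniz rule and (W1) show that multiplication by $c$ costs $C\sup|c|$. The shift of indices by $\mu=\beta-\alpha$ then gives, by (W1), a total factor at most $C\langle c\rangle(\Omega)$ if $\mu_0\ge0$, and $C\langle c\rangle(\Omega)\Theta^{-d}$ if $\mu_0<0$. Now $(3\Theta)^{-d}$ is bounded by each of
\[
\vartheta^{-d}(\Omega/E_-)^{1/2},\qquad(E_+/\Omega)^{1/2},\qquad e^{s/2}.
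\]
We use these bounds for $|\mu|<0$, $|\mu|>0$ and $|\mu|=0$ respectively. By (a) and (b) the factor is at most $C\eps$ in all cases.

For $\cN_\alpha$ use the weight $\tilde w(n)=(1+|n|)^{d-|\alpha|}w_0(n)$, which also satisfies (W3). For every $\partial^\beta v$ occurring in $\cN_\alpha$ we have
\[
w(n+\beta)\ge|t|^Ke^{G-E_-}\tilde w(n),\qquad w(n+\alpha)\le|t|^{-K}e^G\tilde w(n).
\]
Here we used $|\beta|\le|\alpha|$ if $E_+=\infty$, and $|n|\le E_+\le|t|^{-K}$ otherwise. Thus $\partial^\beta v$ is small for the weight $e^{2G/3}\tilde w$. A product of $i\ge2$ such factors has a spare factor $e^{-(2i/3-1)G}\le e^{-iG/6}$. This absorbs the Taylor coefficients of $\cN_\alpha$, which are $O(|t|^{-Ki})$. So the Lipschitz constant of $\cN_\alpha$ tends to $0$ as $s_0\to\infty$, and \eqref{contr} follows.

\emph{Local functions.} The iterates $v^{(j)}=\cT^j0$ satisfy $\|v^{(j)}\|_j\le1$ and $\|v^{(j+1)}-v^{(j)}\|_{j+1}\le2^{-j}$. A bound $w(n)|v_n|\le1$ implies
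\begin{equation}\label{coef}
|v_n|\le e^{-G/2}\,|n|!\prod_i(C/\rho_i)^{n_i}.
\end{equation}
Suppose $E_+<\infty$. Put $N=\lfloor E_+(s)/(20d)\rfloor$, and let $V_s$ be the Taylor polynomial of degree $2N$ of $v^{(N)}$ at $(s,0)$. On $P_s(r/C,\rho/C)$, with a larger $C$, we have $|V_s|\le e^{-G/2}$. For $|s-s'|\le r/C$, Taylor's formula in $s$ and \eqref{coef} give $V_s-V_{s'}=O(2^{-N/2})$.

Rescale this polydisc to $|x_i|<2$. Let $R_\alpha$ be $F_\alpha(u+V_s)$, multiplied by the constant which turns its leading term into $D^\alpha V_s$, where $D=\partial/N$ in the new variables. By \eqref{T} and \eqref{coef}, $|D^{p-\alpha}R_\alpha(0)|\le2^{-N}$ if $p$ is principal, $\alpha=\alpha(p')$ and $|p|\le N+d$.

For arbitrary $\alpha$ and $|n|\le N$, the index $p=n+\alpha$ is principal. Apply $\partial^{p-\bar\alpha}$ to the identity \eqref{ident} for the pair $\alpha,\alpha(p')$. This puts $D^nR_\alpha(0)$ in the form required by Lemma \ref{prop}, with coefficients bounded by $C\langle c\rangle(N)\le C\eps$ up to flat terms. Hence $F_\alpha(u+V_s)=O(N^de^{-\kappa N})$ on a smaller polydisc. Lemma \ref{glue} now gives $v$.

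If $E_+=\infty$, the iterates converge to a fixed point, which is holomorphic by \eqref{coef}. The last argument applies with every $N\ge E_-$, and gives $F_\alpha(u+v)=0$.
\end{proof}

\section{Crossing a wall by exponential integrals}

In this section $(k,b)$ is a wall with $\chi\le0$, and $k>1$ in the logarithmic scale. We use the system of the following gap. Put $\gamma=-\chi/(1-\chi)$, so that $0\le\gamma<1$. The ideal $J^0$ is homogeneous for $\deg\xi_0=\gamma$, $\deg\xi_i=1$. For a constant $\lambda>0$ and a small parameter $\sigma>0$, set
\[
z=\lambda^\chi\sigma^{-b}e^{kx_0},\qquad Y_i=y_i/(\lambda\sigma^{a_i}),\qquad D_0=\partial_z,\qquad D_i=z^{-1}\partial_{Y_i}.
\]

\begin{proposition}\label{wall}
There are $R_0,\kappa_0>0$, depending only on the wall and on $\theta$, with the following property. Let $\lambda,c_0,r_0,A_0>0$ be given, and let $\sigma$ be small enough. Let $u$ have accuracy $c_0z$ for $|\operatorname{Im}x_0|<r_0$, $|Y_i|<R_0$. Then there is $v=O(e^{-cz})$ such that $u+v$ has accuracy $A_0z$ for $|\operatorname{Im}x_0|<r_1$, $|Y_i|<\kappa_0$. The constants $c,r_1>0$ do not depend on $\sigma$.
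\end{proposition}

\subsection{Decoupling}
Call an operator in $D$ \emph{small} if it has bounded order and its coefficients tend to $0$ as $\sigma\to0$ and $s_0\to\infty$. The commutators of the $D_i$ are small. We normalise the equations and rescale the $\xi_i$ by constants depending only on $k$ and $\theta$. Then the linear part of $F_\alpha(u+v)$ is $P_\alpha(D)v$ plus a small operator. By Lemma \ref{initial}, for every relation $Z$ between the $P_\alpha$ the expression $Z(D)F$ equals a small operator applied to $F$.

\begin{lemma}\label{prime}
There are polynomials $g_1,\dots,g_p$, with $g_p=1$, such that for each $l$ the annihilator of $g_l$ modulo $J^0+(g_1,\dots,g_{l-1})$ is generated by a set $\Sigma_l$ of the form
\[
\{\xi_1,\dots,\xi_{j-1}\}\qquad\text{or}\qquad\{\xi_1,\dots,\xi_{j-1},L(\xi_0,\xi_j)\}.
\]
Here $1\le j\le m+1$, and $L$ is homogeneous and monic of some degree $q\ge0$ in $\xi_0$. It depends only on $\xi_0$ if $j=m+1$ or $\gamma=0$.
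\end{lemma}

\begin{proof}
If $1\in J^0$, take $p=1$ and $\Sigma_1=\{1\}$. Otherwise let $\fp$ be a maximal associated prime of $\CC[\xi]/J^0$. It is stable under the connected solvable group generated by the grading and the derivations \eqref{der}. The submodule killed by $\fp$ is stable and torsion free over $\CC[\xi]/\fp$. It contains a nonzero homogeneous element $g_1$ killed by the derivations. The annihilator of $g_1$ is $\fp$, and $J^0+(g_1)$ is stable. We repeat the construction until it stops. The last generator can be taken equal to $1$.

Let $j\ge1$ be the first index with $\xi_j\notin\fp$, or $j=m+1$ if there is none. As $\fp$ is prime, it is stable under $\partial/\partial\xi_i$ for $i>j$. So it is generated by $\xi_1,\dots,\xi_{j-1}$ and a homogeneous prime of $\CC[\xi_0,\xi_j]$ not containing $\xi_j$ (a prime of $\CC[\xi_0]$ if $j=m+1$). Such a prime is zero or generated by some $L$ as stated.
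\end{proof}

Put $v_p=v$, introduce unknowns $v_1,\dots,v_{p-1}$, and add the equations $v_l-g_l(D)v_p=0$. Call the enlarged system $\mathbf F$. Its constant coefficient part $P$ is a presentation matrix of $\CC[\xi]/J^0$ for the generators $g_l$, and has the same relations as before.

Lemma \ref{prime} gives a second presentation $\tilde P$ for these generators. Its rows are indexed by $l$ and $f\in\Sigma_l$, and express $fg_l$ in terms of $g_1,\dots,g_{l-1}$. Write $\tilde P=M_1P$ and $P=M_2\tilde P$, and put
\[
H=M_1(D)\mathbf F,\qquad\tilde F=\mathbf F-M_2(D)H.
\]
The rows of $1-M_2M_1$ are relations for $P$, so $\tilde F$ is a small operator applied to $(H,\tilde F)$. The same holds for $Z(D)H$ if $Z$ is a relation for $\tilde P$. For $f,\tilde f\in\Sigma_l$, the combination $\tilde f\cdot(\text{row }l,f)-f\cdot(\text{row }l,\tilde f)$ is a combination of rows with index smaller than $l$.

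Given $\eps>0$, multiply $v_l$ and $H_{l,f}$ by $\eps^l$, and then take $\sigma$ small. We obtain
\begin{gather}
H_{l,f}=h_{l,f}+f(D)v_l+O(\eps)v+\cN_{l,f}[v],\label{H}\\
\tilde f(D)H_{l,f}-f(D)H_{l,\tilde f}=O(\eps)(H,\tilde F),\qquad\tilde F=O(\eps)(H,\tilde F).\label{Hid}
\end{gather}
Here $h_{l,f}=O(e^{-c_0z/2})$, and $O(\eps)$ stands for an operator in $D$ whose coefficients are $O(\eps)$. All orders are bounded by a number $d_1$ depending only on the wall.

The \emph{selected equations} are $H_{l,\xi_i}=0$ restricted to $Y_1=\dots=Y_{i-1}=0$, and $H_{l,L}=0$ restricted to $Y_1=\dots=Y_{j-1}=0$.

\subsection{The linear problem}
The roots $\xi_0$ of the polynomials $L(\xi_0,\eta)$ are constant multiples of $\eta^\gamma$. Choose $\omega$ of modulus $1$ close to $e^{i\pi/4}$. If $\gamma>0$, we require that no nonzero root be purely imaginary when $\eta$ lies on one of the four rays through $\pm\omega,\pm\bar\omega$. Let $Q$ be the rhombus defined by $\re(\eta Y)\le1$ for $\eta=\pm\omega,\pm\bar\omega$, and put $h(\eta)=\max_Q\re(\eta Y)$. Then $|\eta|\le h(\eta)\le2|\eta|$, and $h(\eta)=|\eta|$ on the rays.

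For each large integer $\ell$ write $z=\ell+\zeta$ and $\Delta_\ell=\{|\zeta|\le r\ell\}\times Q^m$. We shall choose successively $c$ small, $A$ large, $r$ small, $\eps$ small, and the first index $\ell_0$ large. A family of functions is \emph{negligible} if it is $O(e^{-A\ell/4})$ on $\frac13\Delta_\ell$.

\begin{lemma}\label{linear}
For a suitable $R_0$ there is a linear map $\mathcal H$ with the following properties. It is defined on families $f=(f_\ell)$ of right hand sides, continuous on $\Delta_\ell$ and holomorphic inside, with $|f_\ell|\le e^{-4c\ell}$. The functions $V_\ell=(\mathcal Hf)_\ell$ are entire. They and their derivatives of order at most $d_1$ are $O(e^{-5c\ell/2})$ on $\Delta_\ell$, uniformly in $f$. Up to negligible errors:
\begin{enumerate}
\item[(i)] $V_\ell$ solves the linear part of the selected equations with right hand side $f_\ell$;
\item[(ii)] on $Y_1=\dots=Y_{j-1}=0$, the $l$-th component of $V_\ell$ vanishes if $\Sigma_l$ contains no $L$. Otherwise the $l$-th components of $V_\ell$ and $V_{\ell+1}$ have the same $z$-derivatives of order less than $q$ at $z=\ell+1$.
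\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The frequencies.} Put $\nu=c^{1/\gamma}$ if $\gamma>0$, and $\nu=c^2$ if $\gamma=0$. Since $\gamma<1$, we have $\nu/c\to0$ as $c\to0$. Let $\Gamma$ be the union of the disc $|\eta|\le\nu/B$ and of the parts $|\eta|\ge B\nu$ of the four rays. For a large constant $B$ independent of $c$, and for small $c$, all roots satisfy
\begin{equation}\label{hyp}
|\re\xi_0+3c|\ge2c\qquad\text{when }\dist(\eta,\Gamma)\le\nu/B.
\end{equation}
Indeed, let $\gamma>0$. Near the disc the roots are $O(cB^{-\gamma})$. Near the rays a nonzero root has $|\re\xi_0|\ge cB^\gamma/C$. For $\gamma=0$ the roots are constants.

\emph{Step 2. Integral representation.} Every $f$ continuous on $Q^m$ and holomorphic inside can be written as $f=\int e^{\eta\cdot Y}d\fm(\eta)$, where $\fm$ depends linearly on $f$, is supported on $(\ell\Gamma)^m$, and satisfies
\begin{equation}\label{rep}
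\int\prod_i\frac{e^{h(\eta_i)}}{(1+|\eta_i|)^2}\,d|\fm|\le Ce^{C_1B\nu\ell}\sup|f|,\qquad C_1=C_1(m).
\end{equation}
It suffices to treat one variable, with $f$ Banach valued. In Cauchy's formula write $(Y'-Y)^{-1}=\int e^{\eta(Y-Y')}d\eta$, along the ray corresponding to the side that contains $Y'$. This represents $f$ by a density on the four rays, bounded by $Ce^{-|\eta|}\sup|f|$.

Put $\varrho=B\nu\ell$. For $|\eta|\le\varrho$, replace $e^{\eta Y}$ by its Lagrange interpolant in $\eta$ at $n=\lceil50\varrho\rceil$ equidistant points of $[\varrho,2\varrho]\omega$. The moduli of the interpolation coefficients have sum at most $(6e)^n$. The error on $Q$ is at most $(6\varrho)^ne^{4\varrho}/n!\le e^{-\varrho}$. We have represented $f-Tf$ in the required way, where $T$ is an operator of norm $O(e^{-\varrho})$. It remains to apply this to $(1-T)^{-1}f$.

\emph{Step 3. Spaces of measures.} Put $R_1=B(C_1B+2m+2)$ and $R_0=6(R_1+2)$. These numbers do not depend on $c$ or $A$. Define
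\[
W_\ell(\eta)=\sum_{j=1}^m\Bigl(\max\bigl(h(\eta_j)-2\nu\ell/B,\,0\bigr)+R_1\dist(\eta_j,\ell\Gamma)\Bigr).
\]
Each summand is $(R_1+2)$-Lipschitz and vanishes for $|\eta_j|\le\nu\ell/B$. For small $c$ we have
\begin{equation}\label{slow}
|W_{\ell+1}-W_\ell|\le m(2+R_1B)\nu\le c/2 .
\end{equation}
Let $A_1$ be a large constant depending on $A$, assume $A_1r\le\nu$, and put $b_i=\prod_{i'=1}^{i}\min(1/A_1,r\ell/i')$. Then $e^{-\nu\ell}\le b_i\,i!/(r\ell)^i\le1$. For a complex measure $\fm$ on $\NN\times\CC^m$ set
\[
S\fm=\int\frac{\zeta^i}{i!}e^{\eta\cdot Y}d\fm(i,\eta),\qquad\|\fm\|_\ell=e^{3c\ell}\int b_ie^{W_\ell(\eta)}d|\fm|(i,\eta).
\]
For families we take the supremum over $\ell$. We have
\begin{equation}\label{synth}
\sup_{\Delta_\ell}|S\fm|\le e^{((2m+1)\nu-3c)\ell}\|\fm\|_\ell .
\end{equation}
The part of $\fm$ where $i>A\ell$ or some $|\eta_j|>A\ell$ contributes $O(e^{-A\ell/2})\|\fm\|_\ell$ on $\frac12\Delta_\ell$. So it is negligible, together with its derivatives.

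Call $(i,\eta)$ \emph{good} if $i\le A\ell$, $|\eta_j|\le A\ell$ and $\dist(\eta_j,\ell\Gamma)\le\nu\ell/B$ for all $j$. Call a measure good if it is carried by good points. Given $f$ on $\Delta_\ell$, expand it in powers of $\zeta$, apply Step 2, and discard the negligible part. This gives a good measure $\Exp f$ with
\begin{equation}\label{lift}
\|\Exp f\|_\ell\le\ell^Ce^{(3c+C_1B\nu)\ell}\sup|f|,
\end{equation}
and $S\Exp f-f$ is negligible if $f$ is bounded.

We define a linear map $\Pi$ onto good measures. It keeps the good part of $\fm$, discards the negligible part, and replaces the rest $\fm'$ by $\Exp S\fm'$. On the support of $\fm'$ some $\eta_j$ is at distance at least $\nu\ell/B$ from $\ell\Gamma$, so \eqref{synth} improves by a factor $e^{-R_1\nu\ell/B}$. By \eqref{lift} and the choice of $R_1$ we get $\|\Pi\|\le2$. Moreover $S\Pi\fm-S\fm$ is negligible.

\emph{Step 4. Operations on measures.} The following operations lift through $S$, with norms bounded independently of $\ell$.

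Multiplication by $\zeta/(r\ell)$ has norm at most $1$. Multiplication by $Y_j$ is convolution with $(2\pi\sqrt{-1})^{-1}\eta_j^{-2}d\eta_j$ on the circle $|\eta_j|=1/(R_1+2)$, and has norm at most $R_0/2$. Hence multiplication by a function holomorphic for $|\zeta|<2r\ell$, $|Y_j|<R_0$ has norm at most $C$ times its supremum.

The operators $\partial_\zeta$ and $\ell^{-1}\partial_{Y_j}$ are bounded on measures carried by $i,|\eta_j|\le2A\ell$. Integration from $\zeta=0$ has norm at most $1/A_1$. Evaluation of $\partial_\zeta^i$ at $\zeta=1$, for $i<q$, is bounded in terms of $A_1$. Restriction to $Y_j=0$ moves $\eta_j$ to $0$ and has norm at most $1$.

The operator $\ell\int_0^{Y_j}$ sends $e^{\eta_jY_j}$ to $\ell(e^{\eta_jY_j}-1)/\eta_j$. For $|\eta_j|\le\nu\ell/(2B)$ we represent this function by Cauchy's formula in $\eta_j$ on the circle of radius $\nu\ell/B$. The resulting lift has norm $O(B/\nu)$ and preserves good measures.

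\emph{Step 5. The model problem.} Replace the linear part of \eqref{H} by $f(\partial_\zeta,\ell^{-1}\partial_Y)v_l$. The components are now independent. Fix one of them, and let the right hand sides $f_{\xi_i}$, $f_L$ be good measures, restricted as in the selected equations. Put
\[
V_\ell=\sum_{i<j}\ell\int_0^{Y_i}f_{\xi_i}+V'_\ell .
\]
If there is no $L$, take $V'_\ell=0$. Otherwise $V'_\ell$ is independent of $Y_1,\dots,Y_{j-1}$ and solves $L(\partial_\zeta,\eta_j/\ell)V'_\ell=f_L$, with Cauchy data $w_\ell$ at $\zeta=0$. For $A_1$ large and $|\eta_j|\le2A\ell$, this solution is given by a Neumann series. Its $\zeta$-derivatives of order at most $q$ are bounded independently of $r$.

The selected model equations are then satisfied. We also allow a good right hand side in the matching condition (ii), which becomes
\begin{equation}\label{rec}
w_{\ell+1}-M(\eta_j/\ell)\,w_\ell=g_\ell .
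\end{equation}
Here $M$ is the exponential of the companion matrix of $L$, and $g_\ell$ is a good measure that depends boundedly on the data.

We solve \eqref{rec} approximately, for each $\eta$ and by superposition in $\ell$. Let $g$ be concentrated at an index $\ell_1$, and freeze $M$ at $\ell_1$. By \eqref{hyp} the eigenvalues of $M$ have modulus at most $e^{-5c}$ or at least $e^{-c}$. Split $g=g'+g''$ accordingly. For $0\le i<T$ put
\[
w_{\ell_1+1+i}=M^ig',\qquad w_{\ell_1-i}=-M^{-1-i}g'',
\]
and drop the indices below $\ell_0$. By compactness of the set of good $\eta_j/\ell_1$, these vectors are $O(e^{-9ci/2})|g|$ and $O(e^{3ci/2})|g|$. By \eqref{slow} and the factor $e^{3c\ell}$ in the norm, both have norm $O(e^{-ci})\|g\|$. So \eqref{rec} holds with an error of norm at most $(Ce^{-cT}+C_T/\ell_0)\|g\|$. Finally we discard from $V_\ell$ the degrees in $\zeta$ above $A\ell$.

\emph{Step 6. Perturbation.} Let $\mathbf x$ be a family of good data, consisting of right hand sides for (i) and (ii), and let $V$ be given by Step 5. Apply to $V$ the true operators of (i) and (ii). Up to a negligible error the result is $S(\mathbf x+\mathcal E\mathbf x)$, where $\mathcal E$ is the sum of three linear operators:
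\begin{itemize}
\item the error in \eqref{rec};
\item the effect of replacing $z^{-1}$ by $\ell^{-1}$ in $f(D)$, of norm $O(r+1/\ell_0)$ by Steps 4 and 5;
\item the terms $O(\eps)$ of \eqref{H}, of norm at most $C_r\eps$ by Step 4.
\end{itemize}
Choosing $T,r,\eps,\ell_0$ in this order, we get $\|\mathcal E\|\le1/4$. Take $\mathbf x=(1+\Pi\mathcal E)^{-1}(\Exp f,0)$ and $\mathcal Hf=SV$. Properties (i) and (ii) follow. The bounds follow from \eqref{lift} and \eqref{synth}, since $\nu/c$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{wall}}
Take $c\le c_0/20$. The map $f\mapsto-h-\cN[\mathcal Hf]$ is a contraction of the ball $|f_\ell|\le e^{-4c\ell}$. Indeed $\cN[\mathcal Hf]=O(|t|^{-K}e^{-5c\ell})$, with the corresponding Lipschitz bound, and $e^{-cz}$ is flat. At the fixed point, $V_\ell=(\mathcal Hf)_\ell$ solves the selected equations up to negligible errors.

We apply Lemma \ref{prop} to $H$ and $\tilde F$, evaluated at $V_\ell$, on a polydisc in $\frac13\Delta_\ell$ and with $N=\lfloor A\ell/10\rfloor$. The $D_i$ differ from the normalised derivatives of that lemma by factors bounded above and below in terms of $A$ and $r$. These factors are absorbed by taking $\eps$ small. A Taylor coefficient of $H_{l,f}$ which is not selected involves a derivative in some $Y_i$, where $\xi_i$ precedes $f$ in $\Sigma_l$. Take the smallest such $i$. Then \eqref{Hid} with $\tilde f=\xi_i$ expresses this coefficient through selected coefficients of $H_{l,\xi_i}$ and terms $O(\eps)$. The coefficients of $\tilde F$ are covered by \eqref{Hid} directly. Hence $H$, $\tilde F$ and $\mathbf F$ are $O(e^{-\kappa A\ell})$ on $\kappa\Delta_\ell$, for some $\kappa$ depending only on $m$ and $d_1$.

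We apply Lemma \ref{prop} again to $R=V_{\ell+1}-V_\ell$, on a polydisc centred at $z=\ell+1$ and with $N=\lfloor\kappa A\ell/2\rfloor$. Subtracting the equations \eqref{H} gives
\[
f(D)R_l=O(\eps)R+O(e^{-\kappa A\ell}),\qquad f\in\Sigma_l .
\]
This covers the Taylor coefficients containing a derivative in $Y_i$ with $i<j$. It also covers those with at least $q$ derivatives in $z$: after rescaling the disc $|\zeta|<\kappa r\ell$, the terms of $L$ other than $\xi_0^q$ have relative size $O(r)$. The remaining coefficients are controlled by Lemma \ref{linear}(ii). So $R=O(e^{-\kappa'A\ell})$ on $\kappa'\Delta_\ell$, with $\kappa'$ independent of $A$.

Lemma \ref{glue} now gives a holomorphic function whose last component is the required correction. Its accuracy is $\kappa_0Az$ for $|Y_i|<\kappa_0$, with $\kappa_0$ independent of $A$. We take $A\ge A_0/\kappa_0$. \qed

\section{Proof of the main theorem}

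\emph{The starting point.} For $y$ in a closed polydisc, put
\[
u^0=\sum_j\hu_j(y)\,t^j\bigl(1-e^{-\eps_j\tau^2}\bigr),\qquad\eps_j=1/(1+\sup|\hu_j|).
\]
This converges for large $\tau$ with $|\arg\tau|<\pi/8$, and $u^0\sim\hu$. So the $F_\alpha(u^0)$ are flat. In the logarithmic scale $u^0$ has accuracy $2G$, with $G=g(s)e^s$ for some smooth $g$ increasing to infinity.

We follow the logarithmic parameters from $(1,b_0)$, with $b_0$ beyond all walls having $k=1$, to a point with $k=d+2$. We then follow the exponential parameters from $k=0$ to $k=\infty$. Our \emph{stops} are the two logarithmic end points, all walls on the way, and one further exponential parameter, so that there is at least one.

\emph{The induction.} We show that at each stop $(k,b)$ there is an approximate solution of accuracy $C\sigma^{-b}e^{ks}$ and size $(r,(\lambda\sigma^{a_i})_i)$. The positive constants $C,r,\lambda$ depend on the stop but not on $\sigma$, which is chosen last.

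To go from one stop to the next we use Proposition \ref{gap}, for the system of the gap between them. We take for $G$ and $E_-$ fixed fractions of the present accuracy, except that at the first stop we keep the function $G$ above and put $E_-=\sigma^{-b_0}e^s$. We take $E_+=C_+\sigma^{-b}e^{ks}$, where $(k,b)$ is the next stop.

In the exponential scale, a term with relative position $(\fv,\mu)$ satisfies
\begin{equation}\label{size}
\langle c\rangle(C\sigma^{-b}e^{ks})=O\bigl(r^{-\max(\mu_0,0)}\lambda^{-|\mu'|}C^{|\mu|}\,\sigma^{-(b|\mu|+a\cdot\mu')}\,e^{(k|\mu|-\fv)s}\bigr).
\end{equation}
In the logarithmic scale the last factor is $e^{(k|\mu|-\mu_0)s}$ if $\fv=0$, and decreases faster than any exponential if $\fv>0$. The substitution $\delta_0=e^{-x_0}\partial_0$ produces additional terms with fewer derivatives. They are $O(1/E_-)=O(e^{-s})$ on the whole range $[E_-,E_+]$, and so satisfy (a) and (b). Flat coefficients also satisfy these conditions.

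Since $\langle c\rangle(E)$ is monotone in $E$, we need only check terms with $|\mu|<0$ at the lower stop and terms with $|\mu|>0$ at the upper stop. There are four points to consider.

1) Terms of negative weight are small by \eqref{size}, for $\sigma$ small and $s$ large. If a term of \eqref{eq} has $|\mu|=0$ and $\mu_0<0$, then $a\cdot\mu'>0$ because the $a_i$ are close to $1$. Its weight is negative, so $\fv>0$ and the second part of (b) holds.

2) A tie at the lower stop has $|\mu|<0$ and size $O\bigl(r^{-\max(\mu_0,0)}(C\lambda^{-\chi})^{|\mu|}\bigr)$. If $\chi>0$, we make it small by decreasing $\lambda$. If $\chi\le0$, then $\mu_0<0$ and $r$ does not enter. In this case we first apply Proposition \ref{wall}, with $\lambda/R_0$ in place of $\lambda$. It makes $C\lambda^{-\chi}$ as large as we wish, because $\kappa_0$ does not depend on $A_0$.

3) A tie at the upper stop has $|\mu|>0$. It is small once $C_+$ is small.

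4) After the last logarithmic stop the accuracy is a multiple of $\tau^{d+2}$. We pass to the exponential scale with $E_-=C_-s^{d+2}$, and use the system of the first exponential gap. Its terms with $|\mu|<0$ have negative weight for all small $k>0$, so $\fv\ge0$. Hence $\langle c\rangle(E_-)=O(s^{-d-2})$, while $\vartheta$ is of order $1/s$. Thus (b) holds.

After the last stop we use $\prec_\infty$ and $E_+=\infty$. Condition (c) holds by construction, and we obtain an exact solution $u$. It is defined for $\tau$ in a half strip, that is for $t$ in a sector around $\theta$, and for $y$ in a polydisc. All the corrections are flat, so $u\sim\hu$.

\emph{The Gevrey case.} Let $\hu$ be Gevrey of order $1+1/k_0$. By the Gevrey form of the Borel--Ritt theorem, there is $u^0$ on a small sector with $\hu$ as its Gevrey expansion. Gevrey expansions are preserved by differentiation and by composition with holomorphic functions. A function has zero expansion of this order if and only if it is $O(\exp(-c|t|^{-k_0}))$ for some $c>0$; see \cite{Bal} for these facts. So $u^0$ has accuracy $ce^{k_0s}$ in the exponential scale. We start the induction at $(k_0,b_0)$, with $b_0<0$ below all walls having $k=k_0$. Every correction is then $O(\exp(-c'|t|^{-k_0}))$, and $u$ has the same Gevrey expansion as $u^0$. This completes the proof of Theorem \ref{main}. \qed

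\section{Smooth solutions of real systems}

\begin{theorem}\label{real}
Let $U\subset\RR^m$ be open, and let $\Phi$ be real analytic. Let $\hu$ be a real formal solution of \eqref{syst} whose coefficients extend holomorphically to a common neighbourhood of $U$. Near every point of a dense open subset of $\{0\}\times U$ there is a real $C^\infty$ solution $u$, analytic for $t\ne0$, whose Taylor series along $t=0$ is $\hu$.
\end{theorem}

\begin{proof}
We repeat the proof for $\theta=0$ and check that it respects complex conjugation. In Section 2 we use real analytic functions, real balls and generic real linear coordinates. Lemma \ref{prime} holds over $\RR$ with the same proof. The function $u^0$ and the map $\cT$ are real. In Lemma \ref{linear} the equations are real and $\Delta_\ell$ is invariant under conjugation, so on real data we may replace $\mathcal H$ by its real part. In Lemma \ref{glue} we likewise replace $v$ by $\frac12(v(x)+\overline{v(\bar x)})$. We obtain a solution in a sector which is real for $t>0$.

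Changing $t$ into $-t$ gives a real solution for $t<0$ near the same point. By Cauchy's inequalities, all derivatives of both solutions have the expansions obtained by differentiating $\hu$. They therefore join to a $C^\infty$ function, which solves \eqref{syst} on $t=0$ by continuity.
\end{proof}

For example, let two real analytic tensor fields be equivalent under a formal diffeomorphism along $Y$ with coefficients as above. The equivalence is a solution of an analytic system. So the fields are $C^\infty$ equivalent near generic points of $Y$, however degenerate they are along $Y$. A statement of this kind for real hypersurfaces of $\CC^2$, valid at all points, is proved in \cite{KLS} by reduction to ordinary differential equations.

\end{document}
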